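\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{sphere}}
\newtheorem*{thmB}{Theorem \ref{tower}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Fl}{\overline{\F}_\ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Homology spheres of large injectivity radius]{On homology spheres of large injectivity radius\\ and towers with trivial Iwasawa invariants}
\author{Claude}
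\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $m\geq2$, we construct closed hyperbolic $\Z/m\Z$-homology 3-spheres of arbitrarily large injectivity radius. We also show that every closed hyperbolic 3-manifold has a tower of finite covers whose injectivity radii tend to infinity, and in which the first Betti number and the $\ell$-part of the homology, for each prime $\ell$, are eventually constant. This persists after any finite unbranched base change, and gives a topological analogue of Greenberg's conjecture together with Washington's theorem. For the proofs, we introduce amply fibered 3-manifolds and refine the virtual fibering theorem.
\end{abstract}

\maketitle

\section{Introduction}
In the analogy between number fields and 3-manifolds (\cite{Mo}), the class group corresponds to the first homology group, and a field of class number one to an integral homology sphere. Iwasawa's class number formula and Kida's formula have topological counterparts for $\Z_p$-covers (\cite{HMM}, \cite{KM}, \cite{Ue}; see \cite{TU} for $\Z_p^d$-covers). These covers are abelian, so they see only a small part of the fundamental group. If we ask a tower to unwrap every closed geodesic, then even the starting point of that theory, namely that the first Betti number does not grow, is hard to secure. In this paper, we show how to keep the homology fixed at any finite set of primes while the injectivity radius grows.

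The problem goes back to Cooper, who asked whether a large injectivity radius forces $b_1>0$ (\cite[Problem 3.58]{Ki}). Calegari and Dunfield \cite{CD} found a tower of arithmetic rational homology spheres whose injectivity radii tend to infinity. They assumed conjectures from number theory, which Boston and Ellenberg \cite{BE} removed. That tower consists of $p$-group covers, so its layers have $p$-torsion. Brock and Dunfield \cite{BD} constructed integral homology spheres whose injectivity radius is large at most points, but not at all points. Baker, Boileau and Wang \cite{BBW} gave an infinite tower of integral homology spheres, without a claim on the injectivity radius. Recently Guo \cite{Guo} found cofinal towers of link complements in $S^3$; their homology is torsion-free, but their systoles are bounded by \cite{AR}. To our knowledge, it was not known whether mod $\ell$ homology spheres can have arbitrarily large injectivity radius for every prime $\ell$, nor whether a general hyperbolic 3-manifold has covers of arbitrarily large injectivity radius and bounded $b_1$.

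The paper is organized as follows. In Section 2, we give two ways to take a cyclic cover of a fibered 3-manifold without changing its homology with finite coefficients. In Section 3, we recall the arithmetic model for our towers and the facts from number theory that we need. In Section 4, we call a 3-manifold $N$ with $b_1\geq 3$ \emph{amply fibered} if every hyperplane of $H^1(N,\R)$ contains a fibered class. We prove that any loop in such a manifold can be unwrapped by a succession of the covers of Section 2. In Section 5, we show that every closed hyperbolic 3-manifold has an amply fibered finite cover. In Section 6, we deduce the following.

\begin{thmB}
Every closed hyperbolic 3-manifold $M$ has a tower of finite covers $\{M_n\}_n$, with injectivity radii tending to infinity, such that for every finite cover $N\to M$ and every prime $\ell$ the map
$$H_*(N\times_MM_{n+1},\Z_\ell)\to H_*(N\times_MM_n,\Z_\ell)$$
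is an isomorphism for $n\gg0$. In particular, $b_1(M_n)$ is bounded.
\end{thmB}

In Section 7, we combine covers of the 3-chain link with Dehn filling. We find that there is no obstruction, at any finite set of primes, to the integral form of Cooper's question:

\begin{thmA}
For every integer $m\geq2$ and every $R>0$, there is a closed hyperbolic 3-manifold $Y$ with $H_1(Y,\Z/m\Z)=0$ whose injectivity radius exceeds $R$ at every point. It can be taken to be non-arithmetic.
\end{thmA}

The question for integral homology spheres themselves is not settled here.

\section{Covers of finite degree}
\subsection{Dictionary and conventions}
The following table guides the statements. It is not used in the proofs.

\begin{center}
\begin{tabular}{|c||c|}
\hline
Number theory & 3-dimensional topology\\
\hline
class group & $H_1(M)$\\
class number prime to $m$ & $H_1(M,\Z/m\Z)=0$\\
\hline
cyclotomic tower $\{\Q_n\}_n$ & the tower $\{M_n\}_n$ of Section 6\\
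compositum $k\Q_n$ & fiber product $N\times_MM_n$\\
\hline
Greenberg's conjecture and & $H_1(N\times_MM_n,\Z_\ell)$ is eventually\\
Washington's theorem & constant for every $\ell$\\
\hline
\end{tabular}
\end{center}

Our 3-manifolds are compact and oriented, and their boundaries are unions of tori, possibly empty. They are connected, except for fiber products. Covers are finite and unbranched unless otherwise stated. A 3-manifold is hyperbolic if its interior has a complete hyperbolic metric of finite volume.

A class in $H^1(N,\R)$ is \emph{fibered} if it is represented by a closed 1-form which vanishes nowhere, and whose restriction to $\partial N$ vanishes nowhere. The fibered classes form an open set, invariant under scaling and under pull-back to covers. The primitive integral ones are the classes of fibrations $N\to S^1$ with connected fiber (\cite{Th1}).

For a homomorphism $\theta$ to $\Z$ and a nonzero scalar $\zeta$, we write $\zeta^\theta$ for the character $g\mapsto\zeta^{\theta(g)}$. We use the same notation if $\theta$ has values in $\Z/n\Z$ and $\zeta^n=1$.

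Let $\varphi$ be a primitive fibered class with fiber $F$, and let $V$ be a finite-dimensional local system on $N$ over a field. By the Wang sequence, $H_*(N,V)=0$ if and only if $1$ is not an eigenvalue of the monodromy on $H_*(F,V)$. Tensoring $V$ with $\zeta^\varphi$ multiplies the monodromy by $\zeta^{\pm1}$. Hence
\begin{equation}\label{wang}
\#\{\zeta \mid H_*(N,V\otimes\zeta^\varphi)\neq0\}\leq\dim H_*(F,V).
\end{equation}

\subsection{$E$-trivial covers}
\begin{dfn}
Let $E$ be a finite $\pi_1(N)$-module. A cover $N'\to N$ is \emph{$E$-trivial} if its degree is prime to $\#E$ and $H_*(N',E)\to H_*(N,E)$ is bijective.
\end{dfn}

A composite of $E$-trivial covers is $E$-trivial. By the five lemma, to show that a cover is $E$-trivial we may replace $E$ by the direct sum of its composition factors. So in this subsection we assume that $E=\bigoplus_\ell E_\ell$, where $E_\ell$ is an $\F_\ell$-vector space.

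\begin{lem}\label{crit}
Let $\theta:\pi_1(N)\to\Z/n\Z$ be surjective, with $n$ prime to $\#E$. Suppose that $H_*(N,E_\ell\otimes\zeta^\theta)=0$ for every $\ell\mid\#E$ and every $\zeta\in\Fl$ with $\zeta^n=1\neq\zeta$. Then the cover $N'\to N$ defined by $\theta$ is $E$-trivial.
\end{lem}
\begin{proof}
By Shapiro's lemma, $H_*(N',E_\ell)\otimes\Fl=\bigoplus_{\zeta^n=1}H_*(N,E_\ell\otimes\zeta^\theta)$. The covering map induces the projection to the summand $\zeta=1$.
\end{proof}

\begin{lem}\label{cyclic}
Let $\varphi$ be a primitive fibered class of $N$. There is an integer $m\geq1$ such that, for every $n$ prime to $m$, the cover defined by $\varphi \bmod n$ is $E$-trivial.
\end{lem}
\begin{proof}
By \eqref{wang}, for each $\ell$ there are only finitely many $\zeta\in\Fl^\times$ with $H_*(N,E_\ell\otimes\zeta^\varphi)\neq0$. Let $m$ be the product of $\#E$ and the orders of all these $\zeta$, and apply Lemma \ref{crit}.
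\end{proof}

These covers do not change the fiber. The next lemma allows us to unwrap the fiber as well.

\begin{lem}\label{twist}
Let $\varphi$ be a primitive fibered class of $N$, whose fiber $F$ has a cell structure with $c$ cells. Let $q>(\#E)^c$ be a prime, and let $\psi:\pi_1(N)\to\Z/q\Z$ be a homomorphism which is nonzero on $\pi_1(F)$. Then, for some $a\in\Z/q\Z$, the cover defined by $\psi+a\varphi$ is $E$-trivial.
\end{lem}
\begin{proof}
Each $\psi+a\varphi$ is surjective, and $q$ is prime to $\#E$. Let $\zeta\in\Fl$ be a primitive $q$-th root of unity. We call $a$ \emph{bad} for $(\ell,\zeta)$ if $H_*(N,E_\ell\otimes\zeta^{\psi+a\varphi})\neq0$. By \eqref{wang} applied to $V=E_\ell\otimes\zeta^\psi$, at most $c\dim E_\ell$ values of $a$ are bad for $(\ell,\zeta)$.

Since $E_\ell$ is defined over $\F_\ell$, the Frobenius automorphism shows that $(\ell,\zeta)$ and $(\ell,\zeta^\ell)$ have the same bad values. If the Frobenius orbit of $\zeta$ has $o$ elements, then $\ell^o>q$. So there are fewer than $q\log\ell/\log q$ orbits. The number of $a$ that are bad for some pair is therefore at most
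$$\sum_\ell c\dim E_\ell\cdot\frac{q\log\ell}{\log q}=q\cdot\frac{c\log\#E}{\log q}<q.$$
Lemma \ref{crit} applies to any other $a$.
\end{proof}

\section{Class numbers in cyclotomic towers}
Let $\Q_n$ be the $n$-th layer of the $\Z_p$-extension of $\Q$, and let $k$ be a number field. By Iwasawa's formula (\cite{Iw}), the $p$-part of the class number of $k\Q_n$ is $p^{\lambda n+\mu p^n+\nu}$ for $n\gg0$. Greenberg \cite{Gr} conjectured that $\lambda=\mu=0$ if $k$ is totally real. Washington \cite{Wa} proved that the $\ell$-part is bounded for $\ell\neq p$ if $k$ is abelian. Thus one expects the single tower $\{\Q_n\}_n$ to have bounded class numbers at each prime, after any real abelian base change. This is the model for Theorem \ref{tower}.

For a free abelian group $H$ of finite rank, a homomorphism $\varphi:H\to\Z$, and an element $f$ of a group algebra of $H$, let $f_\varphi(t)$ be the Laurent polynomial obtained by $h\mapsto t^{\varphi(h)}$. The next lemma rests on the linear independence of roots of unity that underlies Washington's theorem and Sinnott's proof of it (\cite{Si}).

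\begin{lem}\label{sinnott}
Let $0\neq f\in\F_\ell[H]$, and let $\varphi:H\to\Z$ be injective on the support of $f$. For every sufficiently large prime $p$, there is $J\geq1$ with the following property. If $j\geq J$ and $\theta:H\to\Z/p^j\Z$ is congruent to $\varphi$ modulo $p^J$, then $\zeta^\theta(f)\neq0$ for every $\zeta\in\Fl$ with $\zeta^{p^j}=1\neq\zeta$.
\end{lem}
\begin{proof}
Take an odd prime $p\neq\ell$ such that $\varphi\bmod p$ is injective on the support of $f$, and no nonzero root of $f_\varphi\neq0$ has order divisible by $p$. Let $\kappa$ be the field generated over $\F_\ell$ by the $p$-th roots of unity, and let $p^J$ be the $p$-part of $\#\kappa^\times$. If $\zeta\in\kappa$, then $\zeta^\theta(f)=f_\varphi(\zeta)\neq0$. Otherwise, $\zeta$ has order $p^{J+s}$ with $s\geq1$. It has degree $p^s$ over $\kappa$, and $\zeta^{p^s}\in\kappa$. So powers of $\zeta$ whose exponents are distinct modulo $p$ are linearly independent over $\kappa$. This gives $\zeta^\theta(f)\neq0$.
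\end{proof}

We also use two known results.

\begin{prop}\label{known}
{\rm (1) (Perucca \cite{Pe})} Let $k$ be a number field, let $\lambda\in k^\times$ not be a root of unity, and let $m\geq1$. Then the order of $\lambda$ modulo $\mathfrak q$ is prime to $m$ for a set of primes $\mathfrak q$ of $k$ of positive density, and hence for infinitely many $\mathfrak q$ of degree one.\\
{\rm (2) (Laurent \cite{La})} The Zariski closure of any set of torsion points of $(\C^\times)^b$ is a finite union of translates of subtori by torsion points.
\end{prop}

\section{Amply fibered 3-manifolds}
\subsection{Definition and example}
\begin{dfn}
A 3-manifold $N$ is \emph{amply fibered} if $b_1(N)\geq3$ and every $v\in H_1(N,\R)$ vanishes on some fibered class.
\end{dfn}

Every cover $N'$ of an amply fibered $N$ is amply fibered. Indeed, if the image of $v\in H_1(N',\R)$ in $H_1(N,\R)$ vanishes on a fibered class, then $v$ vanishes on its pull-back.

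\begin{exa}\label{magic}
Let $X$ be the exterior of the alternating 3-chain link $6^3_1$ in $S^3$, known as the magic manifold. It is hyperbolic, the unit ball of its Thurston norm is a parallelepiped, and the cones over all six open faces consist of fibered classes (\cite{Th1}, \cite{KT}). A plane through the center of a parallelepiped meets an open face: otherwise it would contain an edge and the opposite edge, and such a plane contains a diagonal of a face. Hence $X$ is amply fibered.

The three linking numbers are $\pm1$, and we may orient the components so that they are equal. Let $\mu_1,\mu_2,\mu_3$ be the basis of $H_1(X)$ given by the meridians, and put $\sigma=\mu_1+\mu_2+\mu_3$. The $i$-th longitude has class $\pm(\sigma-\mu_i)$. So the first homology of the $i$-th boundary torus $T_i$ injects into $H_1(X)$, with image $\Z\mu_i\oplus\Z\sigma$.
\end{exa}

\subsection{The Alexander module}
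For a 3-manifold $N$, let $K(N)$ be the kernel of the map from $\pi_1(N)$ to $H_1(N)/\text{torsion}$. If $N$ is amply fibered, then $K(N)$ has infinite index in the fundamental group of a fiber, so it is a free group. We show that each nonzero element of $H_1(K(N),\Q)$ is detected by an eigenvalue of infinite order of some monodromy.

\begin{lem}\label{line}
Let $H$ be free abelian of rank $b\geq2$, and let $f\in\C[H]$ have at least two terms. Let $W$ be a Zariski closed subset of $\Hom(H,\C^\times)$ of codimension at least $2$, and let $\mathcal C\subset\Hom(H,\R)$ be a nonempty open cone. Then there are a primitive integral $\varphi\in\mathcal C$ and $\lambda\in\C^\times$ such that $f_\varphi\neq0$, $f_\varphi(\lambda)=0$ and $\lambda^\varphi\notin W$.
\end{lem}
\begin{proof}
Let $e$ be the number of terms of $f$. We may assume that $\mathcal C$ is convex, and we use induction on $b$.

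If $b=2$, then $W$ is finite. Choose a primitive $\varphi\in\mathcal C$ which is injective on the support of $f$, and whose largest and smallest values there differ by more than $e\cdot\#W$. Then $f_\varphi$ has more than $e\cdot\#W$ nonzero roots, counted with multiplicity. A nonzero root of a polynomial with $e$ terms has multiplicity less than $e$, by the Vandermonde determinant. So $f_\varphi$ has more than $\#W$ distinct nonzero roots. Since $\lambda\mapsto\lambda^\varphi$ is injective, one of them works.

Let $b\geq3$. Choose a primitive $h\in H$ such that
(i) some element of $\mathcal C$ vanishes on $h$,
(ii) $h$ is not parallel to a difference of two elements of the support of $f$, and
(iii) the subtorus $T_h=\Hom(H/\langle h\rangle,\C^\times)$ contains no positive-dimensional component of $W$.
This is possible, because (i) holds on a nonempty open cone of $H\otimes\R$, while (ii) and (iii) exclude finitely many proper subspaces. The image of $f$ in $\C[H/\langle h\rangle]$ has $e$ terms, and $\dim(W\cap T_h)\leq b-3$. We apply the induction hypothesis to $H/\langle h\rangle$.
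\end{proof}

\begin{prop}\label{eigen}
Let $N$ be amply fibered, and let $0\neq c\in H_1(K(N),\Q)$. Then there are a primitive fibered class with fiber $F$, and an eigenvalue $\lambda$ of its monodromy on $H_1(F,\C)$, such that $\lambda$ is not a root of unity and the image of $c$ has a nonzero component in the generalized $\lambda$-eigenspace.
\end{prop}
\begin{proof}
Put $H=\pi_1(N)/K(N)$, $\Lambda=\Q[H]$ and $A=H_1(K(N),\Q)=H_1(N,\Lambda)$. For a primitive fibered class $\varphi$ with fiber $F$, put $\Lambda_\varphi=\Q[\Ker(\varphi|_H)]$. Then $A=H_1(F,\Lambda_\varphi)$ is finitely generated over $\Lambda_\varphi$.

We claim that $A$ is torsion-free over $\Lambda_\varphi$. If $\partial F\neq\emptyset$, then $F$ is homotopy equivalent to a graph, and $A$ is a submodule of a free module. If $F$ is closed, then by Poincar\'e duality it suffices to treat $H^1(F,\Lambda_\varphi)$. In a cell structure with one vertex, the coboundary of $y\in\Lambda_\varphi$ is $((h_i-1)y)_i$, where the $h_i$ generate $\Ker(\varphi|_H)$. This group has rank at least $2$, so the elements $h_i-1$ have no common factor. If $z$ is a cocycle and $az$ is the coboundary of $y$, with $a\neq0$, then $a$ divides $y$, and $z$ is a coboundary. This proves the claim.

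Let $\mathfrak p$ be an associated prime of the submodule $\Lambda c$. By the claim, $\mathfrak p\cap\Lambda_\varphi=0$ for every primitive fibered $\varphi$. Since $\Lambda=\Lambda_\varphi[t^{\pm1}]$, the height of $\mathfrak p$ is at most one. Since $A$ is finitely generated over $\Lambda_\varphi$, it is a torsion $\Lambda$-module and $\mathfrak p\neq0$. So $\mathfrak p=(f)$ with $f$ irreducible. Moreover,
\begin{equation}\label{nomono}
\text{$f$ divides no nonzero polynomial in a single element $h\neq1$ of $H$.}
\end{equation}
Indeed, some fibered class vanishes on $h$. As the fibered classes form an open set, some primitive integral fibered class $\varphi$ vanishes on $h$, and such a polynomial lies in $\Lambda_\varphi$.

The element $c$ is nonzero in $A_{\mathfrak p}$, which is a finite direct sum of modules $\Lambda_{\mathfrak p}/(f^k)$. We project to a summand in which $c$ is nonzero, multiply by a power of $f$, and clear denominators. We obtain a $\Lambda$-linear map
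$$\eta:A\to\Lambda/(f^k)\quad\text{with}\quad\eta(c)=uf^{k-1},\quad u\in\Lambda,\quad f\nmid u.$$
Let $W\subset\Hom(H,\C^\times)$ be the union of $\{f=u=0\}$ and the Zariski closure of the set of torsion points of $\{f=0\}$. If this closure had a component of codimension one, then by Proposition \ref{known} (2) it would be $\{h=\omega\}$ for some $h\neq1$ and a root of unity $\omega$. Then $f$ would divide a cyclotomic polynomial in $h$, contrary to \eqref{nomono}. So $W$ has codimension at least $2$.

Lemma \ref{line} gives a primitive fibered $\varphi$ and a root $\lambda$ of $f_\varphi\neq0$ with $\lambda^\varphi\notin W$. Thus $\lambda$ is not a root of unity, and $u_\varphi(\lambda)\neq0$. Let $\mathcal O$ be the localization of $\C[t^{\pm1}]$ at $\lambda$, regarded as a $\Lambda$-algebra through $\varphi$. The map $\eta\otimes\mathcal O$ sends $c$ to $u_\varphi f_\varphi^{k-1}\neq0$ in $\mathcal O/(f_\varphi^k)$. So $c$ is nonzero in $A\otimes_\Lambda\mathcal O$.

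By the universal coefficient spectral sequence, the kernel of $A\otimes_\Lambda\mathcal O\to H_1(N,\mathcal O)$ is a quotient of $\Tor_2^\Lambda(\Q,\mathcal O)$. This vanishes, since $t-1$ is a unit of $\mathcal O$. Finally, $H_1(N,\mathcal O)=H_1(F,\C)\otimes_{\C[t^{\pm1}]}\mathcal O$ is the generalized $\lambda$-eigenspace.
\end{proof}

\subsection{Unwrapping loops}
We say that a cover $N'\to N$ \emph{opens} $\gamma\in\pi_1(N)$ if no conjugate of $\gamma$ lies in $\pi_1(N')$, that is, if no lift of the loop $\gamma$ is closed. Further covers of $N'$ then also open $\gamma$.

\begin{thm}\label{open}
Let $N$ be amply fibered, and let $E$ be a finite $\pi_1(N)$-module. For any finite set of nontrivial elements of $\pi_1(N)$, there is an $E$-trivial cover of $N$ which opens all of them. In particular, if $N$ is hyperbolic, then for every $D>0$ it has an $E$-trivial cover with no closed geodesic of length at most $D$.
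\end{thm}

For the induction we need a relative notion. We call $\gamma\in\pi_1(N)$ \emph{openable} if, for every cover $N_1\to N$ and every finite $\pi_1(N_1)$-module $E$, there is an $E$-trivial cover $N_2\to N_1$ such that $N_2\to N$ opens $\gamma$. Finitely many openable elements can be opened by a single such $N_2$, by treating them one after another.

\begin{lem}\label{visible}
Let $N$ be amply fibered and $\gamma\in\pi_1(N)$. Suppose that $\gamma\notin K(N)$, or that $\gamma\in K(N)$ has nonzero class in $H_1(K(N),\Q)$. Then $\gamma$ is openable.
\end{lem}
\begin{proof}
Let $N_1$ and $E$ be given. In the first case, choose a primitive fibered class $\varphi$ with $\varphi(\gamma)\neq0$. In the second case, choose $\varphi$ and $\lambda$ by Proposition \ref{eigen}. The pull-back of $\varphi$ to $N_1$ is a positive multiple of a primitive fibered class $\varphi_1$. Let $F$ and $F_1$ be the fibers of $\varphi$ and $\varphi_1$, and let $m$ be given by Lemma \ref{cyclic} for $(N_1,\varphi_1,E)$.

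In the first case, the cover of $N_1$ defined by $\varphi_1\bmod n$ works, for any $n>|\varphi(\gamma)|$ prime to $m$.

In the second case, let $\tau$ be the monodromy on $H_1(F)$, let $g$ be the rank of $H_1(F)$, and let $c\in H_1(F)$ be the class of $\gamma$. Put $k=\Q(\lambda)$, and let $c_\lambda\neq0$ be the component of $c$ in the generalized $\lambda$-eigenspace of $H_1(F,k)$. The nonzero vectors among $(\tau-\lambda)^jc_\lambda$, $j\geq0$, are linearly independent. So there is a linear form $\xi:H_1(F,k)\to k$ which factors through the projection to this generalized eigenspace, takes the value $1$ on $c_\lambda$, and vanishes on the other vectors of this list. It satisfies
$$\xi\circ(\tau-\lambda)^g=0,\qquad \xi(\tau^jc)=\lambda^j\quad(j\in\Z).$$

Note that $\lambda$ is an algebraic unit. By Proposition \ref{known} (1), there is a prime $\mathfrak q$ of $k$ with residue field $\F_q$, with $q$ as large as we like, such that the order $n$ of $\lambda$ modulo $\mathfrak q$ is prime to $m$. We take $q$ larger than $m$, than $g$, and than the bound in Lemma \ref{twist} for $F_1$ and $E$. We also require that $\xi(H_1(F))$ be $\mathfrak q$-integral. Let $\psi:\pi_1(F)\to\F_q$ be the reduction of $\xi$. Every conjugate of $\gamma$ in $\pi_1(N)$ lies in $\pi_1(F)$ and has class $\tau^jc$ for some $j$. Hence
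\begin{equation}\label{psi}
\text{$\psi$ is nonzero on every conjugate of $\gamma$.}
\end{equation}

Over $\F_q$ we have $\psi\circ(\tau^q-\lambda)=\psi\circ(\tau-\lambda)^q=0$. So $\psi\circ\tau^{nq}=\psi$, and $\psi$ extends to a homomorphism on the subgroup $\varphi^{-1}(nq\Z)$ of $\pi_1(N)$. Let $N_1'\to N_1$ be the cover defined by $\varphi_1\bmod nq$. It is $E$-trivial by the choice of $m$. It fibers with fiber $F_1$, and its fundamental group lies in $\varphi^{-1}(nq\Z)$.

If $\psi$ vanishes on $\pi_1(F_1)$, put $N_2=N_1'$. Otherwise, let $N_2\to N_1'$ be the $E$-trivial cover given by Lemma \ref{twist}. In both cases $\pi_1(N_2)\cap\pi_1(F)\subset\Ker\psi$. By \eqref{psi}, $N_2\to N$ opens $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
It suffices to show that every nontrivial $\gamma\in\pi_1(N)$ is openable. By Lemma \ref{visible}, we may assume that $\gamma\in K=K(N)$. Fix a basis of the free group $K$, write $\gamma$ as a reduced word, and use induction on its length.

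Let $N_1$ and $E$ be given. By the induction hypothesis, there is an $E$-trivial cover $N_2\to N_1$ such that $N_2\to N$ opens every nonempty proper subword of $\gamma$. Consider the Schreier graph of the action of $K$ on the finite set $\pi_1(N)/\pi_1(N_2)$. Let $x$ be a vertex fixed by $\gamma$. The path which reads $\gamma$ from $x$ is closed and reduced. It has no closed proper subpath, since no proper subword has a fixed point. So it is an embedded cycle, and $\gamma$ has nonzero class in $H_1(K_x,\Q)$, where $K_x$ is the stabilizer of $x$ in $K$.

The stabilizer of $x$ in $\pi_1(N)$ is the fundamental group of $N_2$ at the corresponding base point, and under this identification $K(N_2)\subset K_x$. Hence the closed lift of $\gamma$ at $x$ either lies outside $K(N_2)$ or has nonzero class in $H_1(K(N_2),\Q)$. Since $N_2$ is amply fibered, this lift is openable in $N_2$ by Lemma \ref{visible}. There are finitely many such lifts, so some $E$-trivial cover $N_3\to N_2$ opens all of them. Then $N_3\to N_1$ is $E$-trivial, and $N_3\to N$ opens $\gamma$.

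The last assertion follows because $N$ has only finitely many closed geodesics, primitive or not, of length at most $D$.
\end{proof}

\section{Virtual ample fibering}
\begin{thm}\label{ample}
Every closed hyperbolic 3-manifold has an amply fibered cover.
\end{thm}

\subsection{Known results}
Let $M=\HH^3/\Gamma$ be closed, and let $x$ denote the Thurston norm on $H^1(M,\R)\cong H_2(M,\R)$. We use the following; see \cite{AFW} for a general account.

\begin{enumerate}
\item[(a)] (Thurston \cite{Th1}, Gabai \cite{Ga}) The unit ball of $x$ is a rational polytope. The fibered classes are the open cones over some of its top-dimensional faces, called the \emph{fibered cones}. The preimage of a norm-minimizing surface in a cover is norm-minimizing.
\item[(b)] (Agol \cite{Ag1}, \cite{Ag2}) $M$ has fibered covers with arbitrarily large $b_1$. Every nonzero integral class pulls back, in some cover, to the closure of a fibered cone.
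\item[(c)] (Agol \cite{Ag2}, Haglund--Wise \cite{HW}) After replacing $M$ by a cover, every quasiconvex subgroup of $\Gamma$ is a retract of a subgroup of finite index.
\item[(d)] (Thurston \cite{Th2}, Bonahon \cite{Bo}) If $S\subset M$ is a connected, two-sided, nonseparating, incompressible surface which is not a fiber, then $\pi_1(S)$ is quasiconvex.
\item[(e)] (Gitik--Mitra--Rips--Sageev \cite{GMRS}) For a quasiconvex subgroup $G<\Gamma$, there is $w\geq1$ such that, among any $w+1$ distinct cosets $g_iG$, there are two with $g_iGg_i^{-1}\cap g_jGg_j^{-1}=1$.
\item[(f)] (Gitik \cite{Gi}, with residual finiteness) Two quasiconvex subgroups of $\Gamma$ with trivial intersection have subgroups $A$, $A'$ of finite index which generate a quasiconvex subgroup $A*A'$.
\item[(g)] (Milnor--Wood \cite{Wo}) The Euler class $e$ of a homomorphism $\Gamma\to\PSL_2(\R)$ satisfies $\langle e,s\rangle\leq x(s)$ for all $s\in H_2(M)$.
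\end{enumerate}

\subsection{Proof of Theorem \ref{ample}}
By (b) and (c), we may assume that $b_1(M)\geq3$, that (c) holds for $M$, and that $M$ has a fibered class $\varphi$. After scaling, $\varphi$ is represented by a closed 1-form $\vartheta$ with $|\vartheta|>1$ everywhere. For $\Gamma'<\Gamma$ of finite index, put $M_{\Gamma'}=\HH^3/\Gamma'$. Suppose that no $M_{\Gamma'}$ is amply fibered.

\smallskip\noindent\emph{Step 1: a compatible system of homology classes.}
Let $B(\Gamma')$ be the set of $v\in H_1(M_{\Gamma'},\R)$ which satisfy $v(\varphi)=1$ and vanish on no fibered class. It is nonempty by assumption. If $\omega$ is a closed 1-form on $M_{\Gamma'}$ with $\|\omega\|_\infty\leq1$, then $\vartheta+t\omega$ is fibered for $|t|\leq1$. Hence every $v\in B(\Gamma')$ satisfies
\begin{equation}\label{bound}
|v(\omega)|\leq\|\omega\|_\infty\quad\text{for all closed 1-forms $\omega$.}
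\end{equation}
So $B(\Gamma')$ is bounded. It is also closed, because a nonzero linear form has no zero on an open convex cone exactly when it does not take both signs there. Covering maps send these compact sets into one another, so their inverse limit is nonempty. We fix an element $v$ of it. We can evaluate $v$ on a cohomology class of any $M_{\Gamma'}$, and the value is unchanged by pull-back.

For integral classes $\alpha,\beta$ on $M_{\Gamma'}$, we claim that
\begin{equation}\label{sign}
x(\alpha+\beta)=x(\alpha)+x(\beta)\quad\Longrightarrow\quad v(\alpha)v(\beta)\geq0.
\end{equation}
We may assume that $\alpha$ and $\beta$ are nonzero. By (a) and (b), we may pass to a cover in which $\alpha+\beta$ lies in the closure of a fibered cone. This closure is $\{x=e\}$ for a linear form $e\leq x$. The hypothesis then forces both $\alpha$ and $\beta$ to lie in it, and $v$ does not take both signs there.

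\smallskip\noindent\emph{Step 2: a surface on whose lifts $v$ is nonnegative.}
The vertices of the unit ball of $x$ span $H^1(M,\R)$ and are not fibered. So there is a non-fibered integral class $\alpha$ with $v(\alpha)\neq0$. A norm-minimizing surface dual to $\alpha$ has a component $S$ with $v(S)\neq0$, and we orient $S$ so that $v(S)>0$. It is norm-minimizing, nonseparating and incompressible. It is not a fiber, since otherwise $\alpha$ would be a multiple of its class. By (d), $\pi_1(S)$ is quasiconvex. Let $w$ be given by (e).

By a \emph{plane} we mean a component $P$ of the preimage of $S$ in $\HH^3$. Its stabilizer $\Gamma_P$ is a conjugate of $\pi_1(S)$. Let $v_{\Gamma'}(P)$ be the value of $v$ on the image of $P$ in $M_{\Gamma'}$, which is a component of the preimage of $S$. That preimage is norm-minimizing, so $x$ is additive on its components. By \eqref{sign}, the values of $v$ on these components do not have opposite signs, and their sum is $v(S)>0$. Therefore
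\begin{equation}\label{mono}
v_{\Gamma'}(P)\geq v_{\Gamma''}(P)\geq0\quad\text{whenever }\Gamma''\subset\Gamma'.
\end{equation}

\smallskip\noindent\emph{Step 3: two nearby planes have positive value.}
Fix $r>w/v(S)$. We call $(P,P')$ a \emph{close pair} if the distance between $P$ and $P'$ is at most $2r$ and $\Gamma_P\cap\Gamma_{P'}=1$. There are finitely many $\Gamma$-orbits of close pairs. We claim that for each $\Gamma'$ there is a close pair with $v_{\Gamma'}(P)>0$ and $v_{\Gamma'}(P')>0$.

By truncating and smoothing the signed distance to $P$, we obtain a $\Gamma$-equivariant family of smooth functions $u_P:\HH^3\to[0,1]$ with $|du_P|\leq1/r$, such that outside the $r$-neighborhood of $P$ the function $u_P$ is $0$ on the negative side and $1$ on the positive side. Let $\omega$ be the sum of $du_P$ over the planes with $v_{\Gamma'}(P)>0$. This is a closed 1-form on $M_{\Gamma'}$, dual to the union of the images of these planes. So $v(\omega)=v(S)>w/r$. By \eqref{bound}, some point of $\HH^3$ lies within distance $r$ of more than $w$ of these planes. The claim now follows from (e).

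\smallskip\noindent\emph{Step 4: the contradiction.}
Let $(P,P')$ be a close pair. By (f) and (c), there are subgroups $A<\Gamma_P$ and $A'<\Gamma_{P'}$ of finite index, and a subgroup $\Gamma_1<\Gamma$ of finite index which retracts onto $A*A'$. Let $s,s'\in H_2(M_{\Gamma_1})$ be the classes of the closed oriented surfaces $P/A$ and $P'/A'$. They are positive multiples of the classes of the images of $P$ and $P'$, and
$$x(s)\leq|\chi(P/A)|,\qquad x(s')\leq|\chi(P'/A')|.$$
Choose Fuchsian representations of $A$ and $A'$ with Euler numbers $|\chi(P/A)|$ and $-|\chi(P'/A')|$. They define a homomorphism $\Gamma_1\to A*A'\to\PSL_2(\R)$. By (g),
$$x(s-s')\geq|\chi(P/A)|+|\chi(P'/A')|\geq x(s)+x(s').$$
So equality holds, and \eqref{sign} shows that $v_{\Gamma_1}(P)$ and $v_{\Gamma_1}(P')$ are not both positive. The same argument applies to $(gP,gP')$ and $g\Gamma_1g^{-1}$ for each $g\in\Gamma$.

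Choose such a $\Gamma_1$ for one close pair in each orbit, and let $\Gamma_2$ be the intersection of all their conjugates. It has finite index. By \eqref{mono}, no close pair has $v_{\Gamma_2}(P)>0$ and $v_{\Gamma_2}(P')>0$. This contradicts Step 3. \qed

\section{Towers with trivial Iwasawa invariants}
We can now give the analogue of the picture in Section 3.

\begin{thm}\label{tower}
Let $M$ be a closed hyperbolic 3-manifold, and let $m\geq2$. There is a tower of covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$, with injectivity radii tending to infinity, which has the following properties.\\
{\rm (1)} For all $n\geq1$ and all primes $\ell\mid m$, the map $H_*(M_{n+1},\Z_\ell)\to H_*(M_n,\Z_\ell)$ is an isomorphism. In particular, $b_1(M_n)=b_1(M_1)$.\\
{\rm (2)} For every cover $N\to M$ and every prime $\ell$, the map
$$H_*(N\times_MM_{n+1},\Z_\ell)\to H_*(N\times_MM_n,\Z_\ell)$$
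is an isomorphism for $n\gg0$.\\
Any amply fibered cover of $M$ may be taken as $M_1$.
\end{thm}

Thus the torsion subgroup of $H_1(N\times_MM_n,\Z_\ell)$ has order $\ell^\nu$ for a constant $\nu$ and all $n\gg0$. This is the Iwasawa type formula with $\lambda=\mu=0$, for every $N$ and every $\ell$.

\begin{proof}
Let $M_1$ be amply fibered; such a cover exists by Theorem \ref{ample}. Let $E_1,E_2,\dots$ be a list of all finite $\pi_1(M)$-modules up to isomorphism, starting with the trivial module $E_1=\bigoplus_{\ell\mid m}\F_\ell$. By Theorem \ref{open}, we choose inductively an $(E_1\oplus\dots\oplus E_n)$-trivial cover $M_{n+1}\to M_n$ whose injectivity radius exceeds $n$.

For $E=\F_\ell[\pi_1(M)/\pi_1(N)]$, we have $H_*(M_n,E)=H_*(N\times_MM_n,\F_\ell)$. So the map in (2) is an isomorphism with coefficients in $\F_\ell$ for $n\gg0$. Its mapping cone over $\Z_\ell$ is a finite complex of finitely generated free modules which is acyclic modulo $\ell$, and hence acyclic. This proves (2). The same argument with $E_1$ proves (1).
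\end{proof}

\section{$\Z/m\Z$-homology spheres}
\subsection{Main theorem}
\begin{thm}\label{sphere}
For every integer $m\geq2$ and every $R>0$, there is a closed non-arithmetic hyperbolic 3-manifold $Y$ with $H_1(Y,\Z/m\Z)=0$ whose injectivity radius exceeds $R$ at every point.
\end{thm}

We first open all short geodesics of the magic manifold without changing its homology modulo $m$. We then kill this homology by Dehn filling. The filling creates three short geodesics, and we unwrap them by one more cyclic cover. Slopes of length about $L$ produce geodesics of length about $L^{-2}$, whereas three such slopes allow a cyclic cover of degree about $L^3$.

We use Thurston's Dehn filling theorem in the following form (\cite{Th2}, \cite{NZ}). Consider fillings of all cusps of a fixed hyperbolic 3-manifold, along slopes whose lengths are comparable to $L$. As $L\to\infty$, the filled manifolds are hyperbolic and converge geometrically to the original one. The cores of the solid tori are geodesics of lengths comparable to $L^{-2}$.

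\subsection{The covers and the slopes}
Let $X$, $T_i$, $\mu_i$ and $\sigma$ be as in Example \ref{magic}, and put $H=H_1(X)$. We may assume that $m$ is square-free. By Theorem \ref{open}, there is a $\Z/m\Z$-trivial cover $X'\to X$ with no closed geodesic of length at most $4R$. Let $d$ be its degree, which is prime to $m$. We have $b_1(X')\leq3$, and the number of boundary tori is at most $b_1$. So $X'$ has exactly three boundary tori $T_i'$, and $T_i'\to T_i$ has degree $d$.

Let $\ell\mid m$. By \eqref{wang}, $H_*(X',\chi)=0$ for some character $\chi:H\to\Fl^\times$. In each differential of the cellular chain complex $C_*(X',\F_\ell[H])$, choose a minor of maximal size which is nonzero at this character, and let $f_\ell\neq0$ be the product of these minors. Then
\begin{equation}\label{acyc}
H_*(X',\chi)=0\quad\text{for every $\chi:H\to\Fl^\times$ with }\chi(f_\ell)\neq0.
\end{equation}
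Choose $\varphi:H\to\Z$ which is injective on the support of each $f_\ell$ and satisfies $\varphi(\sigma)\neq0$. Fix a prime $p\nmid 6md\,\varphi(\sigma)$ and an integer $J$ such that Lemma \ref{sinnott} holds for all the $f_\ell$.

\begin{lem}\label{slopes}
Let $r\geq J$, $L=6p^r$ and $n=p^{3r}$. There are primitive classes $\alpha_i\in H_1(T_i)$ and a homomorphism $\theta:H\to\Z/n\Z$ with the following properties.\\
{\rm (1)} The lengths of the $\alpha_i$ are comparable to $L$, with constants independent of $r$.\\
{\rm (2)} The $\alpha_i$ generate a subgroup of index $n$ in $H$.\\
{\rm (3)} $\theta(\alpha_i)=0$ for each $i$, and $\theta\equiv\varphi\pmod{p^J}$.
\end{lem}
\begin{proof}
Put $a_1=L-1$, $a_2=L+1$ and $a_3=2L+1$. These integers are pairwise coprime and prime to $p$. By partial fractions, there are integers $b_i$ with
\begin{equation}\label{pf}
a_1a_2a_3\Bigl(1+\frac{b_1}{a_1}+\frac{b_2}{a_2}+\frac{b_3}{a_3}\Bigr)=n,
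\end{equation}
and we may take $0\leq b_i<a_i$ for $i=1,2$. Since $n<a_1a_2a_3$, we then have $|b_3|<3a_3$.

We replace $(b_1,b_2,b_3)$ by $(b_1+e_1a_1,\ b_2+e_2a_2,\ b_3-(e_1+e_2)a_3)$ with suitable $0\leq e_1,e_2<p^J$. This preserves \eqref{pf} and the bound $b_i=O(L)$, and achieves
$$\varphi(\mu_i)\equiv-\varphi(\sigma)\,b_i/a_i\pmod{p^J}$$
for $i=1,2$. By \eqref{pf}, the congruence holds for $i=3$ as well.

Put $\alpha_i=a_i\mu_i+b_i\sigma$. A common prime factor of $a_i$ and $b_i$ would divide $n$ by \eqref{pf}, so $\alpha_i$ is primitive. Property (1) is clear. The determinant of $\alpha_1,\alpha_2,\alpha_3$ in the basis $\mu_1,\mu_2,\mu_3$ is the left side of \eqref{pf}, which gives (2). Define $\theta(\mu_i)=-\varphi(\sigma)b_i/a_i\in\Z/n\Z$. Then $\theta(\sigma)=\varphi(\sigma)$ by \eqref{pf}, and (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{sphere}}
Let $\alpha_i'=d_i\alpha_i$ be the least positive multiple of $\alpha_i$ which lies in $H_1(T_i')\subset H_1(T_i)$. It is primitive in $H_1(T_i')$, and $d_i\mid d$. Let $Z_r$ be the Dehn filling of $X'$ along $\alpha_1',\alpha_2',\alpha_3'$, with cores $\gamma_1,\gamma_2,\gamma_3$. The map $\theta$ induces $\pi_1(Z_r)\to\Z/n\Z$. Since $\theta(d\sigma)$ is a unit, $\theta$ is surjective on each $H_1(T_i')$, so each $\theta(\gamma_i)$ generates $\Z/n\Z$. Let $Y_r\to Z_r$ be the corresponding cyclic cover.

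\smallskip\noindent\emph{Homology.}
Let $X''$ be the preimage of $X'$ in $Y_r$. By Lemma \ref{sinnott}, \eqref{acyc} and Lemma \ref{crit}, the cover $X''\to X'$ is $\Z/m\Z$-trivial. So $H_1(X'',\Z/m\Z)\to H/mH$ is an isomorphism. The manifold $Y_r$ is obtained from $X''$ by attaching three solid tori, whose meridians map homeomorphically to the curves $\alpha_i'$. Hence
$$H_1(Y_r,\Z/m\Z)\cong H/(mH+\Z d_1\alpha_1+\Z d_2\alpha_2+\Z d_3\alpha_3).$$
This is zero, because the index $d_1d_2d_3n$ is prime to $m$.

\smallskip\noindent\emph{Geometry.}
Let $r\to\infty$, keeping $X'$ fixed. Then $Z_r$ is hyperbolic and converges geometrically to the interior of $X'$. Let $U_r$ be the $2R$-neighborhood of the complement of the three Margulis tubes about the cores. For large $r$, it has a 2-bilipschitz embedding into the interior of $X'$, whose composite with $X'\subset Z_r$ is homotopic to the inclusion.

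Suppose that $Z_r$ has a closed geodesic of length at most $2R$ which is not a power of a core. It is not contained in one of the tubes, so it lies in $U_r$. It gives a loop of length at most $4R$ in the interior of $X'$. By the choice of $X'$, this loop is trivial or peripheral. So the geodesic is null-homotopic or homotopic to a power of a core, a contradiction.

Therefore a closed geodesic of $Y_r$ of length at most $2R$ must project to a power $\gamma_i^j$ with $j\neq0$ and $n\mid j$. Its length is then at least a constant times $nL^{-2}=p^r/36$, which exceeds $2R$ for large $r$. Thus $Y_r$ has no such geodesic, and its injectivity radius exceeds $R$ everywhere.

Finally, the $Z_r$ have bounded volume, and their systoles tend to zero. There are only finitely many arithmetic hyperbolic 3-manifolds of bounded volume (Borel \cite{Bor}). So $Z_r$, and hence $Y_r$, is non-arithmetic for large $r$. \qed

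\begin{rem}
(1) Our covers create torsion at primes not dividing $m$, which we do not control. An integral homology sphere of large injectivity radius would require a further idea.

\noindent(2) The towers of Theorem \ref{tower} need not be regular, and the first cover $M_1\to M$ may increase the homology. We do not know whether every hyperbolic rational homology sphere is covered by rational homology spheres of arbitrarily large injectivity radius.

\noindent(3) Theorem \ref{open} allows cusps, but our proof of Theorem \ref{ample} does not. It would be interesting to know whether every hyperbolic link exterior has an amply fibered cover.
\end{rem}

\end{document}
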